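\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb,geometry}
\usepackage[T1]{fontenc}

\newtheorem*{TheoA}{Theorem A}
\newtheorem*{TheoB}{Theorem B}
\newtheorem*{TheoC}{Theorem C}
\newtheorem*{TheoD}{Theorem D}
\newtheorem{Lemm}{Lemma}
\newtheorem{Coro}{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}{Remark}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ii}{{\rm i}}
\newcommand{\Arg}{\operatorname{Arg}}
\newcommand{\Sine}{{\rm Sine}_\beta}

\begin{document}

\title{Repulsive gases, real zeros and convex ordering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The number of particles which a one-dimensional repulsive gas puts in an interval is studied by means of intersection properties. For a $\beta$-ensemble on the line or on the circle, with any $\beta>0$ and any external potential, this number is shown to be a sum of independent Bernoulli variables, as in the determinantal case $\beta=2$. The same holds for every convex non-increasing pair potential. This gives the local limit theorem for all $\beta$, in particular for the $\Sine$ process. It also gives the uniqueness of the Gibbs measure of the one-dimensional Riesz gas for every exponent $s>1$, at all temperatures and activities. For the circular ensembles and for $\Sine$, the number of particles is moreover shown to decrease with $\beta$ for the convex ordering.
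\end{abstract}

\maketitle

\section{Introduction and presentation of the results}

A gas of $n$ particles on a real interval $E$ is a probability measure
\begin{equation}\label{Gas}
\frac1Z\,\prod_{i<j} f(x_i,x_j)\;\mu(dx_1)\cdots\mu(dx_n),
\end{equation}
where $\mu$ is a $\sigma$-finite measure carrying the external potential, $f\ge 0$ is a symmetric measurable function vanishing on the diagonal and only there, and $0<Z<\infty$. The best known examples are the $\beta$-ensembles, with $f(x,y)=|x-y|^\beta$ on the line and $f(x,y)=|e^{\ii x}-e^{\ii y}|^\beta$ on $E=[0,2\pi)$. In the second case, Lebesgue measure gives the circular $\beta$-ensemble. Its points, extended periodically and multiplied by $n$, converge to the stationary process $\Sine$ of intensity $1/2\pi$, see \cite{KS,VV,VV2}.

This paper deals with the number $N_I$ of particles in an interval $I$. For $\beta=2$ the ensembles are determinantal, and the polynomial $\EE[z^{N_I}]$ has only real zeros. Equivalently, $N_I$ is a sum of independent Bernoulli variables \cite{HKPV}. This explains the theorem of Costin, Lebowitz and Soshnikov \cite{CL,Sos}, by which $N_I$ is asymptotically normal as soon as its variance diverges. From the location of the zeros, Forrester and Lebowitz \cite{FL} deduced a local limit theorem, that is, an estimate for the individual probabilities $\PP[N_I=k]$. They extended it to the bulk of the ensemble $\beta=4$ through identities between gap probabilities.

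For general $\beta$ there are central limit theorems \cite{Kil,KVV,BMP}, variance and Berry-Esseen bounds \cite{NV,FTW} and, very recently, the asymptotics of all cumulants for a fixed arc of the circular ensemble \cite[Section 11.4]{CMNN}. For $\beta\le2$, the log-concavity of the law of $N_I$ can be obtained from the theory of Lorentzian polynomials \cite{ALOV,BH}. To our knowledge, however, it has remained open whether the real zeros and the local limit theorem persist for general $\beta$. We answer both questions positively.

Our approach to convex ordering comes from the paper \cite{FS} by Ferreira and Simon on Mittag-Leffler functions. There, monotonicity in a parameter is reduced to counting the intersections of two curves, and a complicated law is cut into infinitely many elementary factors which are treated one at a time. Here a count of intersections with straight lines, along an infinite factorization, will give a convex ordering. A single intersection will also appear when we order the zeros of two polynomials. We write $X\prec_{cx}Y$ when $\EE[\varphi(X)]\le\EE[\varphi(Y)]$ for every convex $\varphi$, and refer to \cite{SS} for this notion.

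The only assumption needed on the interaction is the crossing inequality
\begin{equation}\label{Cross}
f(a,c)f(b,d)\,\ge\,\max\big\{f(a,b)f(c,d),\;f(a,d)f(b,c)\big\},\qquad a<b<c<d.
\end{equation}
In logarithmic form, this is Kalmanson's condition \cite{Kal} from combinatorial optimization. It holds for all $\beta$-ensembles, on the line and on the circle, by Ptolemy's identity. It also holds for $f(x,y)=e^{-\phi(|x-y|)}$ when $\phi:(0,\infty)\to\RR$ is non-increasing and convex: monotonicity deals with the first term of the maximum, and convexity with the second.

\begin{TheoA}
Assume \eqref{Cross}. For every $n$, every $\mu$ and every interval $I$, the polynomial $\EE[z^{N_I}]$ has only real zeros. In other words, $N_I$ is distributed as a sum of $n$ independent Bernoulli variables.
\end{TheoA}

Arcs are covered by cutting the circle at a suitable point. The proof is an induction on the number of atoms of $\mu$, and it uses no matrix model. Its ancestor is the deletion argument of Heilmann and Lieb \cite{HL}, see also \cite{Hei,CS} for other lattice gases with real zeros. In contrast with the determinantal case, $I$ cannot be an arbitrary set: for every $\beta>2$ the statement fails for a union of two arcs, as explained in Remark \ref{RemA}. The first consequence of Theorem A is the local limit theorem.

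\begin{TheoB}
Let $N$ be one of the variables $N_I$ of Theorem A, or a limit in law of such variables. Then $N$ has a finite mean $m$ and a finite variance $\sigma^2$, and if $\sigma>0$ one has
\begin{equation}\label{LLT}
\sup_{k\in\ZZ}\,\left|\PP[N=k]-\frac{1}{\sigma\sqrt{2\pi}}\,e^{-(k-m)^2/2\sigma^2}\right|\,\le\,\frac{C}{\sigma^2}
\end{equation}
with a universal constant $C$. In particular, for every $\beta>0$ the number of points of $\Sine$ in $[0,L]$ satisfies \eqref{LLT}, with $m=L/2\pi$ and $\sigma^2\sim\frac{2}{\pi^2\beta}\log L$ as $L\to\infty$. This number is also a sum of independent Bernoulli variables.
\end{TheoB}

The second consequence concerns phase transitions. Consider particles on $\RR$ with activity $z>0$ and pair potential $\phi\ge0$, the inverse temperature being included in $\phi$. The classical uniqueness and analyticity theorems in dimension one, such as \cite{CCO,Pap}, require at least $\int^\infty r\phi(r)\,dr<\infty$. For the Riesz gas $\phi(r)=\beta r^{-s}$ this means $s>2$, although the model is well defined for all $s>1$. The remaining range $1<s\le2$ is the one where attractive lattice models do have a transition. See \cite{Lew} for a survey of what is known and expected for Riesz gases, and \cite{MP} for general repulsive potentials at low activity. Here and throughout, we set $\Omega=\CC\setminus(-\infty,0]$.

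\begin{TheoC}
Let $\phi:(0,\infty)\to[0,\infty)$ be convex and integrable at infinity. For every $z>0$, there is exactly one Gibbs measure on $\RR$ with potential $\phi$ and activity $z$. Its correlation functions and the pressure extend holomorphically to $z\in\Omega$. This applies to the Riesz gas for all $s>1$ and $\beta>0$.
\end{TheoC}

No translation invariance or temperedness is assumed. Convexity has been used before against phase transitions in dimension one, by other methods: see \cite{Ker} for antiferromagnetic chains, \cite{EHL} for the log-gas and \cite{Bou} for the canonical Riesz gas on the circle. See also \cite{Ass} for a recent uniqueness theorem on $\Sine$. We are not aware of an earlier proof of Theorem C for the Riesz gas with $1<s\le2$.

Our last result gives an exact meaning to the common statement that the spectrum gets more rigid when $\beta$ grows. Let $N_{n,\beta}(\theta)$ be the number of points of the circular $\beta$-ensemble in an arc of length $\theta\in(0,2\pi)$, and let $N_\beta(L)$ be the number of points of $\Sine$ in $[0,L]$. Their means do not depend on $\beta$.

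\begin{TheoD}
For all $0<\beta<\beta'$ and all $n,\theta,L$, one has
$$N_{n,\beta'}(\theta)\,\prec_{cx}\,N_{n,\beta}(\theta)\qquad\mbox{and}\qquad N_{\beta'}(L)\,\prec_{cx}\,N_\beta(L).$$
In particular, the number variance and the probability of a gap are non-increasing in $\beta$.
\end{TheoD}

The proof starts from the matrix model of \cite{KN,KS}, whose coefficients are built on beta variables. In Corollary \ref{Spa} we deduce that the spacings of every order also decrease for the convex ordering.

\section{Proof of Theorem A}

Let $\HH$ be the open upper half-plane, and let $\mathcal R$ be the set of non-zero polynomials with non-negative coefficients and no zero in $\Omega$. For $P\in\mathcal R$, we denote by $\Arg P$ the continuous determination of the argument of $P$ on $\Omega$ which vanishes on $(0,\infty)$. By Hurwitz's theorem, a non-zero polynomial which is a locally uniform limit of elements of $\mathcal R$ belongs to $\mathcal R$, and the functions $\Arg$ then converge. We begin with a lemma in three variables.

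\begin{Lemm}\label{Three}
Let $p(a,b,c)$ be a homogeneous polynomial with non-negative coefficients. Suppose that it belongs to $\mathcal R$ in each variable, whenever the two others are fixed and positive. Then for every $z\in\HH$, the functions
$$y\mapsto\Arg p(z,1,y)\qquad\mbox{and}\qquad y\mapsto\Arg p(y,1,z)$$
are non-increasing on $(0,\infty)$.
\end{Lemm}

\begin{proof}
We first show that $p(a,1,c)\ne0$ for $a,c\in\HH$. Write $p(a,1,c)=\sum_{k=k_0}^{k_1}q_k(c)a^k$, where $q_{k_0}$ and $q_{k_1}$ are not identically zero. These two polynomials are the limits of $a^{-k_0}p(a,1,\cdot)$ as $a\downarrow0$ and of $a^{-k_1}p(a,1,\cdot)$ as $a\uparrow\infty$, so they belong to $\mathcal R$. Hence $p(\cdot,1,c)$ has exactly $k_1-k_0$ non-zero roots for every $c\in\Omega$, and these depend continuously on $c$.

Let $c\in\HH$. No root lies on the ray $\arg a=0$, by the assumption on the third variable. No root lies on the ray $\arg a=\arg c$ either, because
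$$p(tc,1,c)\,=\,c^{\deg p}\,p(t,1/c,1)\,\ne\,0,\qquad t>0,$$
by the assumption on the second variable. The number of roots in the sector $0<\arg a<\arg c$ is therefore constant for $c\in\HH$. It equals zero, since the non-zero roots tend to negative numbers as $c\to1$. This settles the case $\arg a\le\arg c$, and the other case is symmetric.

For $z\in\HH$, the roots $y_j$ of $p(z,1,\cdot)$ thus satisfy $\Im y_j\le0$, and for $y>0$ we get
$$\frac{\partial}{\partial y}\Arg p(z,1,y)\,=\,\sum_j\Im\frac{1}{y-y_j}\,\le\,0.$$
The second function is treated in the same way.
\end{proof}

We next consider a finite ordered set $V$ of sites, with numbers $f_{ij}=f_{ji}$ which vanish exactly for $i=j$ and satisfy \eqref{Cross}. If four sites are drawn on a circle, \eqref{Cross} says that the product over the two diagonals dominates the product over each pair of opposite sides. Hence it is preserved by a cyclic relabelling, and of course by deleting sites. An arc is a possibly empty set of cyclically consecutive sites. For $u\in\CC^V$, put
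$$Z_n^V(u)\,=\,\sum_{S\subset V,\,|S|=n}\;\prod_{\{i,j\}\subset S}f_{ij}\,\prod_{i\in S}u_i,$$
where the first product runs over pairs of distinct sites. Vectors are multiplied coordinatewise, $f_v$ is the vector $(f_{vj})_j$, and $z^I$ is the vector equal to $z$ on $I$ and to $1$ elsewhere. Sorting the sets $S$ according to whether they contain $v$, and using $f_{vv}=0$, we find
\begin{equation}\label{Del}
Z_n^V(u)\,=\,Z_n^{V\setminus v}(u)+u_v\,Z_{n-1}^{V\setminus v}(f_vu)\qquad\mbox{and}\qquad Z_{n-1}^{V\setminus v}(f_vu)\,=\,Z_{n-1}^{V}(f_vu).
\end{equation}
Our aim is to prove the following statement for all $m$.

\medskip

\noindent $({\rm P}_m)$ \emph{If $|V|=m$, then $z\mapsto Z_n^V(wz^I)$ belongs to $\mathcal R$ for all $0\le n\le m$, all arcs $I$ and all positive vectors $w$.}

\medskip

The next lemma is the single intersection principle. Its assumption means that every multiple of $g$ crosses $h$ at most once, in a given direction.

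\begin{Lemm}\label{Single}
Assume $({\rm P}_m)$. Let $W=\{1,\ldots,m\}$ and $I=\{1,\ldots,t\}$ with $0\le t\le m$. If $g,h$ are positive vectors and $j\mapsto h_j/g_j$ is non-increasing, then
$$\Arg Z_n^W(gz^I)\,\le\,\Arg Z_n^W(hz^I),\qquad z\in\HH,\quad 0\le n\le m.$$
\end{Lemm}

\begin{proof}
Up to a positive constant, which does not change the argument, $h$ is obtained from $g$ by finitely many multiplications by vectors $y^J$, with $y\ge1$ and $J=\{1,\ldots,s\}$. So it suffices to show that $y\mapsto\Arg Z_n^W(gy^Jz^I)$ is non-decreasing, for every positive $g$. The three arcs
$$A=I\cap J,\qquad B=(I\cup J)\setminus A,\qquad C=W\setminus(I\cup J)$$
form a partition of $W$. By $({\rm P}_m)$, the polynomial $p(a,b,c)=Z_n^W(g\,a^Ab^Bc^C)$ satisfies the assumptions of Lemma \ref{Three}. If $s\ge t$, then
$$\Arg Z_n^W(gy^Jz^I)\,=\,\Arg p(yz,y,1)\,=\,\Arg p(z,1,1/y).$$
If $s<t$, then
$$\Arg Z_n^W(gy^Jz^I)\,=\,\Arg p(yz,z,1)\,=\,n\arg z-\Arg p(y,1,1/\bar z),$$
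and $1/\bar z\in\HH$. Both expressions are non-decreasing in $y$ by Lemma \ref{Three}.
\end{proof}

For $z\in\HH$, let $\Sigma(z)=\{\zeta\ne0,\ 0\le\arg\zeta\le\arg z\}$. This sector is stable under addition. If $P,Q\in\mathcal R$ and $P(z)/Q(z)\in\Sigma(z)$ for all $z\in\HH$, then
\begin{equation}\label{Princ}
0\,\le\,\Arg P(z)-\Arg Q(z)\,\le\,\arg z,\qquad z\in\HH.
\end{equation}
Indeed, the difference and the principal argument of $P/Q$ are continuous on $\HH\cup(0,\infty)$, agree modulo $2\pi$ and vanish on $(0,\infty)$. Conversely, \eqref{Princ} implies $P(z)/Q(z)\in\Sigma(z)$. We will prove $({\rm P}_m)$ together with a second statement.

\medskip

\noindent $({\rm Q}_m)$ \emph{Let $V=\{0,1,\ldots,m\}$, $W=V\setminus 0$ and $I=\{1,\ldots,t\}$ with $0\le t\le m$. For all $1\le n\le m$, all positive $w$ and all $z\in\HH$, one has, with $u=wz^I$,}
$$\frac{Z_n^W(u)}{Z_{n-1}^W(f_0u)}\,\in\,\Sigma(z).$$

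The statement $({\rm P}_1)$ is clear and $({\rm Q}_0)$ is void. Let us show that $({\rm P}_m)$ and $({\rm Q}_{m-1})$ imply $({\rm Q}_m)$. For $n=m$, the quotient has the form $(\sum_jc_j/u_j)^{-1}$ with $c_j>0$, and it belongs to $\Sigma(z)$ because every $u_j$ does. Suppose now $n\le m-1$. By \eqref{Cross} and $f_{11}=f_{mm}=0$, we have
$$f_{1j}f_{0k}\,\le\,f_{0j}f_{1k}\qquad\mbox{and}\qquad f_{0j}f_{km}\,\le\,f_{0k}f_{jm},\qquad 1\le j<k\le m.$$
Thus $f_1/f_0$ is non-decreasing and $f_m/f_0$ is non-increasing on $W$. In this sense, the field created by the new site $0$ lies between the fields of its two neighbours. Lemma \ref{Single} gives
\begin{equation}\label{Sand}
\Arg Z_{n-1}^W(f_1u)\,\le\,\Arg Z_{n-1}^W(f_0u)\,\le\,\Arg Z_{n-1}^W(f_mu).
\end{equation}
To be precise, we apply the lemma with $f_{11}$ and $f_{mm}$ replaced by a small $\varepsilon>0$, and we let $\varepsilon\to0$. The limit polynomials are not zero, since $n-1\le m-1$.

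For $v\in\{1,m\}$, Formula \eqref{Del} shows that
$$\frac{Z_n^W(u)}{Z_{n-1}^W(f_vu)}\,=\,u_v+\frac{Z_n^{W\setminus v}(u)}{Z_{n-1}^{W\setminus v}(f_vu)}\cdot$$
Relabel $W$ cyclically so that $v$ comes first. For both values of $v$, the set $I\setminus v$ is then an initial segment of $W\setminus v$, so the last quotient belongs to $\Sigma(z)$ by $({\rm Q}_{m-1})$. Since $u_v\in\Sigma(z)$, the left-hand side belongs to $\Sigma(z)$ too. Combining \eqref{Princ} and \eqref{Sand}, we obtain
\begin{align*}
0\,\le\,\Arg Z_n^W(u)-\Arg Z_{n-1}^W(f_mu)\,&\le\,\Arg Z_n^W(u)-\Arg Z_{n-1}^W(f_0u)\\
&\le\,\Arg Z_n^W(u)-\Arg Z_{n-1}^W(f_1u)\,\le\,\arg z,
\end{align*}
which is $({\rm Q}_m)$.

Let us now deduce $({\rm P}_{m+1})$. The cases $n=0$, $n=m+1$ and $I=\emptyset$ give monomials. Otherwise, we relabel the sites cyclically so that $V=\{0,\ldots,m\}$ and $I=\{0,\ldots,t\}$. With $u=wz^I$ and $z\in\HH$, Formula \eqref{Del} reads
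$$Z_n^V(u)\,=\,Z_{n-1}^W(f_0u)\left(w_0z+\frac{Z_n^W(u)}{Z_{n-1}^W(f_0u)}\right).$$
The first factor is not zero by $({\rm P}_m)$, and the second belongs to $\Sigma(z)$ by $({\rm Q}_m)$. So there is no zero in $\HH$, and hence none in $\Omega$ because the coefficients are non-negative. The induction is complete, and the theorem is proved when $\mu$ has finite support.

In general, write $\mu(dx)=w(x)\mu_0(dx)$, where $\mu_0$ is a probability and $0<w<\infty$. Let $X_1,X_2,\ldots$ be independent with law $\mu_0$, and set $\mu_M=M^{-1}\sum_{i\le M}w(X_i)\delta_{X_i}$. The polynomial
$$\int z^{\#\{i,\;x_i\in I\}}\prod_{i<j}f(x_i,x_j)\;\mu_M(dx_1)\cdots\mu_M(dx_n)$$
is either zero or in $\mathcal R$. Since $f$ vanishes on the diagonal, each of its coefficients is a $U$-statistic with an integrable kernel, multiplied by a factor tending to one. By the strong law of large numbers for $U$-statistics, the polynomial converges a.s. to $Z\,\EE[z^{N_I}]$ as $M\to\infty$. Hence $\EE[z^{N_I}]\in\mathcal R$, which means that
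$$\EE[z^{N_I}]\,=\,\prod_{j=1}^n(1-p_j+p_jz)$$
for some $p_1,\ldots,p_n\in[0,1]$.
\qed

\begin{Rem}\label{RemA}
(a) Take the circular ensemble with $n=2$ and the set $A=[0,\pi/2)\cup[\pi,3\pi/2)$. Then ${\rm Var}\,N_A=2\,\PP[x_1,x_2\in A]=\EE[1-2T/\pi]$, where $T$ is the distance from $x_1-x_2$ to $\pi\ZZ$. The density of $T$ on $(0,\pi/2)$ is proportional to $\sin^\beta(t/2)+\cos^\beta(t/2)$, which is constant for $\beta=2$ and decreasing for $\beta>2$. So the variance equals $1/2$ for $\beta=2$ and exceeds $1/2$ for $\beta>2$. A sum of two independent Bernoulli variables has variance at most $1/2$. Hence neither Theorem A nor Theorem D extends to a union of two arcs.

\medskip

(b) All the classical inequalities for Bernoulli sums, surveyed in \cite{Pit}, now apply to $N_I$. If $m$ and $\sigma^2$ are its mean and variance, then the sequence $\PP[N_I=k]/\binom nk$ is log-concave, $N_I$ is dominated for the convex ordering by the binomial law with parameters $n$ and $m/n$, and
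$$\PP[|N_I-m|\ge x]\,\le\,2\exp\left(-\frac{x^2}{2\sigma^2+2x/3}\right),\qquad x>0.$$
\end{Rem}

\section{Proof of Theorem B}

For a finite Bernoulli sum the bound \eqref{LLT} is classical, see \cite{Can,Pit}, and we only recall the argument. Let $v_j\le1/4$ be the variances of the summands, and let $\chi_j$ be their centered characteristic functions. For $|t|\le\pi$ one has
$$|\chi_j(t)|\,=\,\big(1-4v_j\sin^2(t/2)\big)^{1/2}\,\le\,e^{-2v_jt^2/\pi^2}\qquad\mbox{and}\qquad|\chi_j(t)-e^{-v_jt^2/2}|\,\le\,v_j|t|^3.$$
Replacing the factors one by one, we get
$$\Big|\prod_j\chi_j(t)-e^{-\sigma^2t^2/2}\Big|\,\le\,2\sigma^2|t|^3e^{-2\sigma^2t^2/\pi^2}.$$
The integral of the right-hand side over $\RR$ is a constant times $\sigma^{-2}$, and $\int_{|t|>\pi}e^{-\sigma^2t^2/2}dt\le\sigma^{-2}$. Fourier inversion gives \eqref{LLT}.

Suppose now that Bernoulli sums $N_\ell$ converge in law to $N$. Their means are bounded by some constant $M$. Otherwise, the inequality ${\rm Var}\,N_\ell\le\EE[N_\ell]$ would force a subsequence to tend to infinity in probability. Thus $|\EE[z^{N_\ell}]|\le e^{M|z-1|}$ on $\CC$, and the generating functions converge locally uniformly by Vitali's theorem. The means and variances converge as well, and \eqref{LLT} passes to the limit. Moreover, by Laguerre's theorem on limits of polynomials with non-positive zeros,
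$$\EE[z^N]\,=\,e^{\kappa(z-1)}\prod_{j\ge1}(1-p_j+p_jz),\qquad\kappa\ge0,\quad p_j\in[0,1],\quad\sum_jp_j<\infty.$$

This applies to $N_\beta(L)$, which is the limit in law of $N_{n,\beta}(L/n)$. Holcomb and Valk\'o \cite{HV} have shown that $\log\PP[N_\beta(L)\ge k]\sim-\frac\beta2k^2\log k$ as $k\to\infty$. This is incompatible with a Poisson component, so that $\kappa=0$. Finally, it is proved in \cite{KVV} that $(N_\beta(L)-L/2\pi)/\sqrt{\log L}$ converges in law to a centered Gaussian variable with variance $2/\pi^2\beta$. Fatou's lemma gives $\sigma\to\infty$, and then $(N_\beta(L)-L/2\pi)/\sigma$ is asymptotically standard normal by \eqref{LLT}. Comparing the two limits yields $\sigma^2\sim\frac2{\pi^2\beta}\log L$.
\qed

\begin{Rem}
(a) The last argument turns any central limit theorem for $N_I$ with a diverging normalization into a local one. This applies for instance to the theorem of Killip \cite{Kil} for the circular and Jacobi ensembles.

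\medskip

(b) For $\beta=2$, the parameters $p_j$ are the eigenvalues of the correlation kernel restricted to $I$, and their distribution follows the law of Landau and Widom \cite{LW}. This law has an analogue for every $\beta$, if one uses the result of the preprint \cite[Section 11.4]{CMNN} that for fixed $\theta$ each cumulant of order $r\ge3$ of $N_{n,\beta}(\theta)$ has a finite limit as $n\to\infty$. The cumulants of a Bernoulli variable satisfy $\kappa_r(p)=p(1-p)\kappa_{r-1}'(p)$, where $\kappa_{r-1}'$ has degree $r-2$ and, for $r\ge3$, integral zero on $[0,1]$. Since $\sigma^2\sim\frac2{\pi^2\beta}\log n$ by \cite{Kil} and the above argument, the method of moments shows that $\sigma^{-2}\sum_jp_j(1-p_j)\delta_{p_j}$ converges to the uniform law on $[0,1]$. Hence, for $0<a<b<1$,
$$\#\{j,\ a<p_j<b\}\,\sim\,\frac{2\log n}{\pi^2\beta}\,\log\left(\frac{b(1-a)}{a(1-b)}\right).$$
\end{Rem}

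\section{Proof of Theorem C}

The assumptions imply that $\phi$ is non-increasing and tends to zero at infinity. We set $f(x,y)=e^{-\phi(|x-y|)}$ for $x\ne y$ and $f(x,x)=0$, so that \eqref{Cross} holds and
$$c_\phi\,=\,\int_\RR(1-f(0,y))\,dy\,<\,\infty.$$
For a finite family of points $X=(x_1,\ldots,x_k)$, we write $|X|=k$, $F(X)=\prod_{i<j}f(x_i,x_j)$ and $f_X=\prod_if(x_i,\cdot)$. For a finite measure $\mu$ with bounded support, the grand partition function is the entire function
$$\Xi(z;\mu)\,=\,\sum_{k\ge0}\frac{z^k}{k!}\,I_k\qquad\mbox{with}\qquad I_k=\int F\,d\mu^{\otimes k}\,\le\,\mu(\RR)^k\quad\mbox{and}\quad I_0=1.$$
We first show that
\begin{equation}\label{LY}
\Xi(z;\mu)\,\ne\,0,\qquad z\in\Omega.
\end{equation}
Let $I$ be a bounded interval containing the support of $\mu$, and let $\nu_R$ be the uniform probability on $[R,2R]$. For $R$ large, Theorem A applied to $\mu+\nu_R$ shows that
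$$\sum_{k=0}^n\binom nkz^k\int F\,d\mu^{\otimes k}\,d\nu_R^{\otimes(n-k)}\,\in\,\mathcal R.$$
As $R\to\infty$ the integral tends to $I_k$, by scaling and dominated convergence. Hence $\sum_k\binom nk(z/n)^kI_k\in\mathcal R$. These polynomials converge locally uniformly to $\Xi(z;\mu)$ as $n\to\infty$, and \eqref{LY} follows from Hurwitz's theorem.

We will go from \eqref{LY} to uniqueness by analytic continuation from small activities. This strategy goes back to Lebowitz and Penrose \cite{LP}, and the use of omitted values to obtain uniform bounds is as in Regts \cite{Reg}. Call a weight any measurable function $w:\RR\to[0,1]$ with bounded support, identified with the measure $w(x)dx$, and put
$$r_w(X;z)\,=\,\frac{\Xi(z;wf_X)}{\Xi(z;w)}\cdot$$
This function is holomorphic on $\Omega$, and it takes values in $(0,1]$ for $z>0$.

\begin{Lemm}\label{Conv}
There exist functions $r(X;\cdot)$, holomorphic on $\Omega$, such that $r_{w_\ell}(X;z)\to r(X;z)$ for all $X$, all $z\in\Omega$ and all sequences of weights $w_\ell$ tending pointwise to $1$.
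\end{Lemm}

\begin{proof}
Fix a weight $w$ and a point $x$, and set $h(z)=z\,r_w(x;z)$. For every $t>0$ one has
$$\Xi(z;w+t\delta_x)\,=\,\Xi(z;w)\,(1+t\,h(z)).$$
By \eqref{LY}, the function $h$ omits the values $0$ and $-1/t$, so it maps $\Omega$ into $\Omega$. Then $\sqrt h$ has positive real part on $\Omega$, and $0<h(1)\le1$. By the Schwarz lemma, $h$ is bounded on each compact $K\subset\Omega$ by a constant depending only on $K$. Since $r_w(X\cup x;z)=r_w(X;z)\,r_{wf_X}(x;z)$, we get
\begin{equation}\label{Mon}
|r_w(X;z)|\,\le\,C_K^{|X|},\qquad z\in K,
\end{equation}
uniformly in $w$ and $X$.

We next use the Kirkwood-Salsburg equations, as in \cite{Rue}. Writing $f(x,y)=1+(f(x,y)-1)$ in $\Xi(z;wf_Xf_x)$ and expanding the product gives
$$r_w(X\cup x;z)\,=\,\sum_{k\ge0}\frac{z^k}{k!}\int_{\RR^k}\Big(\prod_{y\in Y}(f(x,y)-1)\,w(y)f_X(y)\Big)F(Y)\,r_w(X\cup Y;z)\,dY.$$
Let $z>0$ satisfy $ezc_\phi<1$, and let $w_\ell,w'_\ell$ be two sequences of weights tending pointwise to $1$. Set
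$$\delta(X)\,=\,\limsup_{\ell\to\infty}|r_{w_\ell}(X;z)-r_{w'_\ell}(X;z)|\qquad\mbox{and}\qquad M\,=\,\sup_Xe^{-|X|}\delta(X)\,\le\,1.$$
All integrands are dominated by $\prod_{y\in Y}(1-f(x,y))$, so Fatou's lemma yields
$$\delta(X\cup x)\,\le\,\sum_{k\ge0}\frac{(zc_\phi)^k}{k!}\,Me^{|X|+k}\,=\,Me^{|X|+ezc_\phi}.$$
As $\delta(\emptyset)=0$, it follows that $M\le e^{ezc_\phi-1}M$, whence $M=0$. Applied to two subsequences of the same sequence, this shows that $r_{w_\ell}(X;z)$ is a Cauchy sequence. Applied to two different sequences, it shows that the limit does not depend on the sequence. By \eqref{Mon} and Vitali's theorem, both facts extend to all $z\in\Omega$, with a holomorphic limit.
\end{proof}

A Gibbs measure with activity $z>0$ is the law of a point process $\omega$ with the following property. For every $L$, given the points outside $[-L,L]$, the configuration inside has law
$$\frac{1}{\Xi(z;w_{L,\omega})}\sum_{k\ge0}\frac{z^k}{k!}\,F(X)\prod_{i=1}^kw_{L,\omega}(x_i)\,dx_i,\qquad w_{L,\omega}(x)={\bf 1}_{\{|x|\le L\}}\prod_{y\in\omega,\,|y|>L}f(x,y).$$
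Such a measure exists by \cite{Rue2}, because $\phi$ is either zero, or non-negative and superstable. For any Gibbs measure, the definition shows that the correlation functions are given on $[-L,L]^k$ by
\begin{equation}\label{Corr}
\rho(X)\,=\,z^kF(X)\;\EE\Big[r_{w_{L,\omega}}(X;z)\prod_{i=1}^kw_{L,\omega}(x_i)\Big]\,\le\,z^k.
\end{equation}
In particular the intensity is at most $z$, so the sum of $\phi(|y|/2)$ over the points $y\in\omega$ with $|y|>2$ is a.s. finite. For $L\ge2\max(1,|x|)$, we have
$$-\log w_{L,\omega}(x)\,\le\,\sum_{y\in\omega,\,|y|>L}\phi(|y|/2).$$
Hence a.s. $w_{L,\omega}\to1$ pointwise as $L\to\infty$. Lemma \ref{Conv} and dominated convergence in \eqref{Corr} give
$$\rho(X)\,=\,z^kF(X)\,r(X;z).$$
The right-hand side is holomorphic on $\Omega$ and does not depend on the Gibbs measure. Correlation functions bounded by $z^k$ determine the law of a point process, and uniqueness follows.

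It remains to consider the pressure, which is the limit of $P_L(z)=L^{-1}\log\Xi(z;{\bf 1}_{[0,L]})$. For $z>0$ the limit exists by subadditivity, because $f\le1$. Moreover $0\le P_L(1)\le1$, and
$$P_L'(z)\,=\,\frac1L\int_0^Lr_{{\bf 1}_{[0,L]}}(x;z)\,dx$$
is locally bounded on $\Omega$, uniformly in $L$, by \eqref{Mon}. A last application of Vitali's theorem ends the proof.
\qed

\begin{Rem}
(a) The proof is unchanged if Lebesgue measure is replaced by the counting measure on $\ZZ$. It gives the uniqueness of the Gibbs measure for antiferromagnetic Ising chains with convex summable couplings, at every positive temperature and in every constant field.

\medskip

(b) Theorem A also holds for Riesz gases with $0<s\le1$, but the above proof needs $c_\phi<\infty$. It says nothing about uniqueness in that range, nor about analyticity with respect to the temperature.
\end{Rem}

\section{Proof of Theorem D}

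For $\lambda>0$, let $\Theta_\lambda$ be the law on the unit disc with density $\frac\lambda\pi(1-|\gamma|^2)^{\lambda-1}$. It is rotation invariant, and $|\gamma|^2$ is a beta variable with parameters $1$ and $\lambda$. For $x\in\RR$ and $|\gamma|<1$, set
$$T(x,\gamma)\,=\,x+2\,\Im\big(\log(1-\gamma)-\log(1-\gamma e^{\ii x})\big).$$
We use the following description of the circular $\beta$-ensemble, which is due to Killip and Nenciu \cite{KN} and, in this form, to Killip and Stoiciu \cite[Section 2]{KS}. Let $\gamma_k$ have law $\Theta_{\lambda_k}$ with $\lambda_k=\beta(k+1)/2$, let $\eta$ be uniform on $[0,2\pi)$, and suppose all these variables independent. Define
$$\psi_0(\theta)=\theta,\qquad\psi_{k+1}(\theta)=\theta+T(\psi_k(\theta),\gamma_k).$$
Then $\psi_{n-1}$ is continuous, increasing and vanishes at zero, and the set $\{\theta,\ \psi_{n-1}(\theta)\in\eta+2\pi\ZZ\}$ is distributed as the periodic extension of the ensemble with $n$ points.

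Let $\varphi$ be convex, and let $g$ be the convex function which equals $\varphi(k)$ at $2\pi k$ and is affine between these points. Integrating over $\eta$ shows that $\EE[\varphi(N_{n,\beta}(\theta))]=\EE[g(\psi_{n-1}(\theta))]$. For continuous $h$, put $K_\lambda h(x)=\EE[h(T(x,\gamma))]$, where $\gamma$ has law $\Theta_\lambda$. By the Markov property,
\begin{equation}\label{Chain}
\EE[\varphi(N_{n,\beta}(\theta))]\,=\,g_0(\theta),\qquad\mbox{where}\quad g_{n-1}=g\quad\mbox{and}\quad g_k=K_{\lambda_k}\big(g_{k+1}(\theta+\cdot)\big).
\end{equation}
The theorem will follow from two properties of these operators.

\begin{Lemm}\label{Ker}
Let $h:\RR\to\RR$ be convex. Then $\lambda\mapsto K_\lambda h(x)$ is non-increasing for every $x$, and $K_\lambda h$ is convex for every $\lambda>0$.
\end{Lemm}

\begin{proof}
The function $\gamma\mapsto T(x,\gamma)$ is harmonic and bounded. Hence $\gamma\mapsto h(T(x,\gamma))$ is subharmonic, and its circular means are non-decreasing in the radius. Since $\PP[|\gamma|^2>t]=(1-t)^\lambda$ decreases in $\lambda$, the first claim follows.

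For the second claim, write $u_\lambda=K_\lambda h$. The bound $|T(x,\gamma)-x|\le4\arcsin|\gamma|$ shows that $u_\lambda$ is continuous, and that $u_\lambda\to h$ locally uniformly as $\lambda\to\infty$. It is also clear that $u_\lambda=h$ on $2\pi\ZZ$. Let us prove that $u_\lambda$ is smooth outside $2\pi\ZZ$, with
\begin{equation}\label{Res}
u_\lambda(x)-u_{\lambda+1}(x)\,=\,\frac{4\sin^2(x/2)}{\lambda(\lambda+1)}\;u_\lambda''(x).
\end{equation}
Since $T(x+2\pi,\gamma)=T(x,\gamma)+2\pi$, we may suppose $0<x<2\pi$. Put $\xi=e^{\ii x/2}$. The map $\gamma\mapsto\zeta=\xi(1-\gamma)/(1-\gamma e^{\ii x})$ sends the disc conformally onto $\HH$ and $0$ to $\xi$, and $T(x,\gamma)=2\arg\zeta$. Changing the variable, we get $u_\lambda(x)=U_\lambda(e^{\ii x/2})$, where for all $\xi\in\HH$ we set
$$U_\lambda(\xi)\,=\,\frac{\lambda}{4\pi}\int_\HH v(\xi,\zeta)^{\lambda+1}\,h(2\arg\zeta)\,\frac{d^2\zeta}{(\Im\zeta)^2},\qquad v(\xi,\zeta)\,=\,1-\left|\frac{\xi-\zeta}{\xi-\bar\zeta}\right|^2=\,\frac{4\,\Im\xi\,\Im\zeta}{|\xi-\bar\zeta|^2}\cdot$$
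The hyperbolic Laplacian $\Delta_\HH=(\Im\xi)^2\Delta_\xi$ reads $\frac14(1-|\tau|^2)^2\Delta_\tau$ in the variable $\tau=(\xi-\zeta)/(\xi-\bar\zeta)$. Since $v=1-|\tau|^2$, a direct computation gives
$$\Delta_\HH\,v^{\lambda+1}\,=\,\lambda(\lambda+1)\,v^{\lambda+1}-(\lambda+1)^2\,v^{\lambda+2}.$$
The derivatives of $v^{\lambda+1}$ in $\xi$ are $O(v^{\lambda+1})$, uniformly in $\zeta$ and locally uniformly in $\xi$. So we can differentiate under the integral, and $\Delta_\HH U_\lambda=\lambda(\lambda+1)(U_\lambda-U_{\lambda+1})$. On the other hand $U_\lambda$ is invariant under dilations, whence $U_\lambda(\xi)=u_\lambda(2\arg\xi)$ and $\Delta_\HH U_\lambda(e^{\ii x/2})=4\sin^2(x/2)\,u_\lambda''(x)$. This proves \eqref{Res}.

Formula \eqref{Res} factorizes $K_\lambda$ into a resolvent and $K_{\lambda+1}$, and so into infinitely many resolvents. We show that no factor can create the sign sequence $-+-$ in the comparison with a straight line. Fix $J=[-2\pi M,2\pi M]$ with $M$ a positive integer. For a continuous function $u$, let $D(u)\ge0$ be the supremum of the heights by which $u$ exceeds its chords over subintervals of $J$. Then $D$ is continuous for the uniform norm on $J$, and $D(u)=0$ if and only if $u$ is convex on $J$. We claim that
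\begin{equation}\label{Def}
D(u_\lambda)\,\le\,D(u_{\lambda+1}).
\end{equation}
Let $\ell$ be the affine function which agrees with $u_\lambda$ at two points $a<b$ of $J$. Suppose that $u_\lambda-\ell$ has a maximum $d>0$ on $[a,b]$, attained at $x$. Let $a'$ and $b'$ be points where $u_\lambda-\ell$ attains its minimum on $[-2\pi M,x]$ and on $[x,2\pi M]$ respectively. Both minima are non-positive, so $a'<x<b'$. Each of these three points either belongs to $2\pi\ZZ$, where $u_{\lambda+1}=u_\lambda$, or is an interior local extremum of $u_\lambda-\ell$, where \eqref{Res} gives the sign of $u_\lambda-u_{\lambda+1}$. In all cases,
$$u_{\lambda+1}(a')\le\ell(a'),\qquad u_{\lambda+1}(x)\ge\ell(x)+d,\qquad u_{\lambda+1}(b')\le\ell(b').$$
Hence $D(u_{\lambda+1})\ge d$, which proves \eqref{Def}. Iterating, we obtain
$$D(u_\lambda)\,\le\,\lim_{j\to\infty}D(u_{\lambda+j})\,=\,D(h)\,=\,0.$$
Since $M$ is arbitrary, $u_\lambda$ is convex on $\RR$.
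\end{proof}

By Lemma \ref{Ker}, all the functions $g_k$ in \eqref{Chain} are convex. Let $\tilde g_k$ and $\tilde\lambda_k>\lambda_k$ be the corresponding objects for $\beta'$. We have $\tilde g_{n-1}=g_{n-1}$, and if $\tilde g_{k+1}\le g_{k+1}$, then
$$\tilde g_k\,\le\,K_{\tilde\lambda_k}\big(g_{k+1}(\theta+\cdot)\big)\,\le\,K_{\lambda_k}\big(g_{k+1}(\theta+\cdot)\big)\,=\,g_k.$$
Therefore $\tilde g_0\le g_0$, which is the first ordering. Taking $\theta=L/n$ and letting $n\to\infty$, we get $\EE[(t-N_{\beta'}(L))_+]\le\EE[(t-N_\beta(L))_+]$ for all real $t$. As the two means are equal, this is equivalent to the second ordering, see \cite[Section 3.A]{SS}. The statements on the variance and on gaps correspond to $\varphi(k)=k^2$ and $\varphi(k)=(1-k)_+$.
\qed

\medskip

We conclude with the spacings. For $1\le k\le n-1$, let $S_{n,\beta}^{(k)}$ be the angle from a uniformly chosen point of the circular $\beta$-ensemble to the $k$-th next point. Log-concavity and concentration of gaps for a fixed $\beta$ are studied in \cite{Joh}. The following result compares different values of $\beta$.

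\begin{Coro}\label{Spa}
For all $0<\beta<\beta'$ and $1\le k\le n-1$, one has $S^{(k)}_{n,\beta'}\prec_{cx}S^{(k)}_{n,\beta}$.
\end{Coro}

\begin{proof}
Both variables take values in $(0,2\pi)$ and have mean $2\pi k/n$. List the periodically extended points in increasing order. Then $(N_{n,\beta}(\theta)-k)_+$ is the number of indices $i$ such that $x_i$ and $x_{i+k}$ both lie in $(0,\theta]$. Averaging over rotations gives
$$\EE[(N_{n,\beta}(\theta)-k)_+]\,=\,\frac n{2\pi}\;\EE\big[(\theta-S^{(k)}_{n,\beta})_+\big],\qquad0<\theta<2\pi,$$
and the left-hand side is non-increasing in $\beta$ by Theorem D.
\end{proof}

\begin{Rem}
(a) If $\varphi$ is convex and not affine on $\{0,\ldots,n\}$, then $\beta\mapsto\EE[\varphi(N_{n,\beta}(\theta))]$ is strictly decreasing. Indeed, this function is real analytic, and it is not constant: it tends to $g(n\theta)$ as $\beta\to\infty$, and to the strictly larger binomial expectation as $\beta\to0$.

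\medskip

(b) The inequality \eqref{Def} is a form of the variation-diminishing property of Green kernels \cite{Kar}. The scheme of the proof, where convexity is propagated backwards along a martingale, is familiar from the comparison of volatilities \cite{Hob}. Formula \eqref{Res} is related to the coupling of the circular ensembles with hyperbolic Brownian motion in \cite{VV2}.
\end{Rem}

\end{document}
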